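# Convergence of Entropy Stable Space-Time Discontinuous Galerkin Schemes with Spectral Viscosity for Hyperbolic Systems with Shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Entropy stability alone does not show that a numerical solution converges once shocks have formed. We prove convergence for the space-time discontinuous Galerkin spectral element method (DGSEM) of Friedrich et al., supplemented by an entropy stable spectral viscosity. The result covers every one-dimensional strictly hyperbolic system with a convex entropy, including the full Euler equations. The polynomial degrees and the CFL number are arbitrary, no limiter or sensor is used, and nothing is assumed about the computed solution. For data of small total variation, and locally in time for large data with weak jumps, the discrete solution exists, stays admissible, has bounded variation and converges in $L^1$ to the entropy solution. With the same parameters the method is high-order accurate for smooth solutions, and also outside the range of influence of discontinuities. The main step extends the Bianchini–Bressan estimates to equations with nonlocal antidiffusion. It also yields convergence of Tadmor's Fourier spectral viscosity method for general systems.

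## 1 Introduction

We study high-order approximations of the system
$$
u_t+f(u)_x=0,\qquad u(0,\cdot)=\bar u, \tag{1.1}
$$
on $\mathbb T=\mathbb R/L\mathbb Z$, with states in an open convex set $\mathcal U\subset\mathbb R^n$. The flux is smooth, and there is a smooth entropy $s$ with $s''>0$ and entropy flux $f^s$. We set
$$
w=s'(u),\qquad H=(s'')^{-1}=\frac{\partial u}{\partial w},\qquad \Phi=w\cdot u-s,\qquad \Psi=w\cdot f-f^s .
$$
Functions of the state are regarded as functions of either $u$ or $w$. The matrices $H=\Phi''(w)$ and $\partial f/\partial w=\Psi''(w)$ are symmetric.

Tadmor [26] characterized the two-point fluxes that conserve entropy. Summation-by-parts (SBP) operators lift them to high order in space [9, 18], and Friedrich et al. [19] did the same in time. Their space-time DGSEM is built from symmetric and consistent two-point functions with
$$
(w_b-w_a)\cdot u^\#(w_a,w_b)=\Phi_b-\Phi_a,\qquad (w_b-w_a)\cdot f^\#(w_a,w_b)=\Psi_b-\Psi_a. \tag{1.2}
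$$
It satisfies a fully discrete entropy inequality without exact integration.

Such methods are intended for flows with shocks, but their convergence theory does not reach that case for systems. The recent error estimates [12, 25] concern smooth solutions. Strong convergence past shocks is available for scalar laws, e.g. [28]. For systems one obtains measure-valued limits, after assuming bounds on the computed solution [21, 23].

For general strictly hyperbolic systems, convergence is known for Glimm's scheme [20], front tracking [5], vanishing viscosity [4] and the first-order semi-discrete upwind scheme [3]. Compensated compactness treats certain $2\times2$ systems [16]. Bressan, Chiri and Shen [6] describe the fully discrete case as a major open problem, and they prove error bounds that are conditional on the total variation staying small. This condition can fail even for Godunov's scheme [2].

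The main result of this work is an unconditional convergence theorem for a scheme of arbitrary order. We add to the scheme of [19] a viscosity of strength $\varepsilon=h^\alpha$ that acts only on frequencies above a cutoff $m$. This is Tadmor's *spectral viscosity* [27], for which entropy stable DGSEM variants were developed in [24]. Its existing theory [11, 27] rests on scalar techniques or compensated compactness. Let $q$ be the smaller of the polynomial degrees in space and time, let $0<\alpha<q/(q+2)$, and let $m$ be a sufficiently small positive power of $1/\varepsilon$. We prove that the resulting scheme

- is conservative and entropy stable (Theorem 1);
- converges with order $q$ to smooth solutions (Theorem 2);
- is solvable, has bounded total variation and converges to the entropy solution for data of locally small variation, through shock formation and wave interactions (Theorem 4);
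- keeps order $q-(q+1)\alpha$ outside the range of influence of the discontinuities (Theorem 5).

To our knowledge, no high-order method was previously known to converge to discontinuous solutions of general systems, or of the full Euler equations, without assumptions on the computed solution. Theorem 6 gives the corresponding result for the Fourier method.

The difficulty is the following. The plain viscosity $\varepsilon u_{xx}$ is covered by Bianchini and Bressan [4], but it limits the accuracy to first order. Spectral viscosity restores the accuracy by adding a nonlocal antidiffusion of size about $\varepsilon m$. The $L^1$ stability in [4] holds only while the total variation is small, and an $L^1$ perturbation controls the total variation only if it is $o(\varepsilon)$. The antidiffusion is therefore too large to be treated as an error. We instead build it into a larger hyperbolic system (Theorem 3).

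Section 2 defines the scheme and carries out its entropy analysis. Section 3 treats solutions with shocks, first on the continuous and then on the discrete level. Section 4 applies the results to the Euler equations, and Section 5 states what remains open. Two technical proofs and the Fourier method are in the appendices.

### 1.1 Nomenclature

| Symbol | Meaning |
|---|---|
| $M,\ N,\ q$ | Degrees in time and space, both at least one, and $q=\min\{M,N\}$ |
| $h,\ \Delta t$ | Element width and time step; a *time level* is a multiple of $\Delta t$ |
| $U,\ W=w(U)$ | Nodal values of the approximation |
| $U_h(t)$ | Piecewise polynomial interpolant of the outgoing values at the time level $t$ |
| $\langle\cdot,\cdot\rangle,\ \Vert\cdot\Vert$ | Discrete spatial inner product and norm |
| $[\![\cdot]\!]$ | Right minus left value at an element interface |
| $\mathrm{TV}(v;I)$ | Total variation on $I$; periodic functions are extended to $\mathbb R$ |
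| $X\lesssim Y$ | $X\le CY$ with $C$ independent of $h$ |

## 2 The space-time DGSEM with spectral viscosity

We fix $\nu>0$ and $0<\alpha<1$, and we use uniform meshes with
$$
\Delta t=\nu h,\qquad \varepsilon=h^\alpha,\qquad 1\le m\le\varepsilon^{-1/2}. \tag{2.1}
$$

### 2.1 Building blocks of the approximation

Each element carries $N+1$ Legendre–Gauss–Lobatto (LGL) nodes with weights $\omega_i$ and derivative matrix $D$. The matrix $Q=\operatorname{diag}(\omega)D$ satisfies $Q\mathbf 1=0$ and $Q+Q^T=\operatorname{diag}(-1,0,\dots,0,1)$. The temporal analogues of degree $M$ are $\omega^t_\sigma$, $D^t$ and $Q^t$. We write
$$
\langle\varphi,\varphi'\rangle=\frac h2\sum_{\rm elements}\sum_i\omega_i\,\varphi_i\cdot\varphi_i',\qquad \int_hX=\frac{\Delta t}2\sum_\sigma\omega^t_\sigma X_\sigma ,
$$
where the second expression is the quadrature over one time slab. Note that $\|\varphi\|_\infty\lesssim h^{-1/2}\|\varphi\|$.

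We use the one-sided gradient of the local DG method [14],
$$
(\nabla_h\varphi)_i=\frac2h\Big((D\varphi)_i+\frac{\delta_{iN}}{\omega_N}[\![\varphi]\!]\Big),
$$
with the jump taken at the right end of the element. The first term represents a polynomial of degree less than $N$, and a nonzero second term one of degree exactly $N$. Equivalence of norms on the reference element therefore gives
$$
\|\nabla_h\varphi\|^2\simeq\frac1h\Big(\sum_{\rm elements}\sum_{i,j}|\varphi_i-\varphi_j|^2+\sum_{\rm interfaces}|[\![\varphi]\!]|^2\Big). \tag{2.2}
$$
The SBP property gives
$$
\langle y,\nabla_h\varphi\rangle=-\langle\nabla_hy,\varphi\rangle\qquad\text{if } y \text{ has no jumps}. \tag{2.3}
$$

Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $K=K_m$ be the Fourier multiplier with symbol $\chi(\xi/m)$. Its periodic kernel satisfies, for all $j$ and $l$,
$$
|\partial_x^jk_m(x)|\lesssim m^{1+j}(1+m|x|)^{-l},\qquad |x|\le L/2. \tag{2.4}
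$$
The discrete filter $(K^h\varphi)(x)=\langle k_m(x-\cdot),\varphi\rangle$ is symmetric. By (2.3), (2.4) and Schur's test,
$$
\|K^h\varphi\|_\infty\lesssim\|\varphi\|_\infty,\qquad \|K^h\varphi\|\lesssim\|\varphi\|,\qquad \|K^h\nabla_h\varphi\|\lesssim m\|\varphi\|. \tag{2.5}
$$
The filtered gradient is $P=(I-K^h)\nabla_h$.

### 2.2 The space-time scheme

Let $u^\#$ and $f^\#$ be smooth, symmetric and consistent, and let them satisfy (1.2). The interface flux is $f^*=f^\#-\frac12\Lambda[\![W]\!]$, where $\Lambda$ is positive semidefinite and locally Lipschitz in the two states. We discretize
$$
v_t+f(v)_x=g[v]_x,\qquad g[v]=\varepsilon(I-K)\big[H(v)(I-K)w(v)_x\big]. \tag{2.6}
$$
On a slab with incoming values $U^-$, we seek grid functions $W_0,\dots,W_M$ such that
$$
\mathcal R(W;\varphi):=A_T(W;\varphi)+\int_h\big(A_S(W;\varphi)+A_V(W;\varphi)\big)=0 \tag{2.7}
$$
for all $\varphi=(\varphi_0,\dots,\varphi_M)$. The temporal part is
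$$
\begin{aligned}
A_T(W;\varphi)&=\sum_{\sigma,\theta}2Q^t_{\sigma\theta}\langle u^\#(W_\sigma,W_\theta),\varphi_\sigma\rangle+\langle U_0-U^-,\varphi_0\rangle\\
&=\sum_{\sigma,\theta}Q^t_{\sigma\theta}\langle u^\#(W_\sigma,W_\theta),\varphi_\sigma-\varphi_\theta\rangle+\langle U_M,\varphi_M\rangle-\langle U^-,\varphi_0\rangle ,
\end{aligned}\tag{2.8}
$$
where the two forms agree by the SBP property. At each temporal node the spatial and viscous parts are
$$
\begin{aligned}
A_S(W;\varphi)&=\sum_{\rm elements}\sum_{i,j}Q_{ij}(\varphi_i-\varphi_j)\cdot f^\#(W_i,W_j)-\sum_{\rm interfaces}[\![\varphi]\!]\cdot f^*,\\
A_V(W;\varphi)&=\varepsilon\langle H(W)PW,P\varphi\rangle .
\end{aligned}
$$
The next slab receives $U_M$, and the first slab receives the nodal values of $K_{1/\varepsilon}\bar u$. Without $A_V$, (2.7) is the one-dimensional scheme of [19] with upwind temporal states.

### 2.3 Discrete entropy analysis

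**Theorem 1 (Entropy stability).** *Every solution of (2.7) satisfies $\langle U_M,1\rangle=\langle U^-,1\rangle$ and $\langle s(U_M),1\rangle\le\langle s(U^-),1\rangle$.*

*Proof.* Constant test functions give conservation. For the entropy we follow [19] and take $\varphi=W$. The SBP property gives $\sum_{i,j}Q_{ij}(y_i-y_j)=y_0-y_N$, and likewise in time. By (1.2) and the convexity of $s$,
$$
\begin{aligned}
A_T(W;W)&=\langle s(U_M)-s(U_0)-W_0\cdot(U^--U_0),1\rangle\ge\langle s(U_M)-s(U^-),1\rangle,\\
A_S(W;W)&=\tfrac12\sum_{\rm interfaces}[\![W]\!]\cdot\Lambda[\![W]\!]\ge0 .
\end{aligned}\tag{2.9}
$$
Finally, $A_V(W;W)\ge0$ because $H>0$. ∎

### 2.4 Discrete relative entropy analysis

The next lemma compares the scheme with a function that is smooth on a scale $\ell$, for a time of order $\ell$. It is proved in Appendix A.

**Lemma 1 (Local error).** *Let $\ell\in\{\varepsilon,1\}$ and $\kappa=h/\ell$, and assume $\kappa^q=o(h^{1/2})$. Let $t_0$ be a time level and $t_1-t_0\lesssim\ell$. Let $v$ be smooth on $[t_0,t_1]\times\mathbb T$, with values in a fixed compact subset of $\mathcal U$, and suppose that*
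$$
|\partial_{t,x}^jv|\lesssim\ell^{-j}\quad(j\le2N+2),\qquad |v_t+f(v)_x-g[v]_x|\lesssim\kappa^q/\ell .
$$
*Suppose that the incoming values at $t_0$ satisfy $\|W^--w(v(t_0))\|\lesssim\kappa^q$. Then, for small $h$, (2.7) has a solution on all slabs in $[t_0,t_1]$, and $E=W-w(v)$ satisfies*
$$
\max_{{\rm slabs},\,\sigma}\|E_\sigma\|^2+\varepsilon\sum_{\rm slabs}\int_h\|\nabla_hE\|^2\le C\kappa^{2q}. \tag{2.10}
$$
*On each slab it is the only solution with $\max_\sigma\|W_\sigma-W^-\|_\infty\le c$. The constants $C,c>0$ depend on $v$ only through the compact set and the constants in the hypotheses.*

By *the solution of the scheme* we always mean this locally unique one.

**Theorem 2 (High-order accuracy).** *Let $u$ be a smooth solution of (1.1) on $[0,T]\times\mathbb T$, and let $m\ge\varepsilon^{-\gamma}$ for some $\gamma>0$. For small $h$ the scheme is solvable up to time $T$, and $\|U_h(t)-u(t)\|_{L^2}\lesssim h^q$ at all time levels $t\le T$.*

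*Proof.* Apply Lemma 1 with $\ell=1$ and $v=u$. For every $j$ we have $|g[u]_x|\lesssim\|(I-K)w(u)\|_{C^2}\lesssim m^{-j}$ and $|K_{1/\varepsilon}\bar u-\bar u|\lesssim\varepsilon^j$. ∎

## 3 Convergence in the presence of shocks

Fix a compact set $\mathcal C\subset\mathcal U$ on which (1.1) is strictly hyperbolic. Write $\mathcal C_r$ for its closed $r$-neighborhood, and fix $r\le1$ with $\mathcal C_{2r}\subset\mathcal U$. We consider data $\bar u:\mathbb T\to\mathcal C$ with
$$
\mathrm{TV}(\bar u;[x,x+T])\le\delta_0\qquad\text{for all }x\in\mathbb R, \tag{3.1}
$$
where $T$ is the final time. Rescaling $t$ and $x$ by the same factor changes $L,h,\varepsilon,m$ only by constant factors. In the proofs we therefore take $T=1$. Implicit constants may depend on $L$ and $T$, but the thresholds $\delta_0,\delta_1,\gamma_0$ below do not.

### 3.1 Continuous analysis

Let $\mathcal D(\delta)$ be the set of $V:\mathbb R\to\mathbb R^n$ with $\mathrm{TV}(V)\le\delta$ and $V(-\infty)\in\mathcal C$. We use the following published results.

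**Vanishing viscosity** [4, Theorem 1]. *For any smooth system that is strictly hyperbolic near a compact set $\mathcal C$, there are $\delta,C>0$ with the following properties. For $\varepsilon>0$ and $V\in\mathcal D(\delta)$, the equation $v_t+f(v)_x=\varepsilon v_{xx}$ has a global solution $S^\varepsilon_tV$, and*
$$
\begin{gathered}
\mathrm{TV}(S_t^\varepsilon V)\le C\,\mathrm{TV}(V),\qquad \|S_t^\varepsilon V-S_t^\varepsilon V'\|_{L^1}\le C\|V-V'\|_{L^1},\\
\|S_t^\varepsilon V-S_{t'}^\varepsilon V\|_{L^1}\le C\big(|t-t'|+|\sqrt{\varepsilon t}-\sqrt{\varepsilon t'}|\big).
\end{gathered}
$$
*As $\varepsilon\to0$, $S_t^\varepsilon V$ converges in $L^1_{\rm loc}$ to a Liu-admissible weak solution $S_tV$, which we call the entropy solution.*

**Rates** [8, 7]. *For small total variation and bounded times, $\|S^\varepsilon_tV-S_tV\|_{L^1}$ is $O(\sqrt\varepsilon\,|\ln\varepsilon|)$ if all fields are genuinely nonlinear. It is $O(\varepsilon^{1/4})$ if each field is genuinely nonlinear or linearly degenerate.*

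Since $H(v)w(v)_x=v_x$, equation (2.6) can be written as
$$
v_t+\big(f(v)+a+H(v)b\big)_x=\varepsilon v_{xx},\qquad b=\varepsilon Kw(v)_x,\quad a=\varepsilon Kv_x-K[H(v)b]. \tag{3.2}
$$
The coefficients $a$ and $b$ are smooth in $x$ however rough $v$ is. This leads us to the equation
$$
v_t+\big(f(v)+G(t,x,v)\big)_x=\varepsilon v_{xx},\qquad x\in\mathbb R, \tag{3.3}
$$
with prescribed $G$. We denote its solution operator by $S(t,t')$.

**Theorem 3 (Stability under flux perturbations).** *For every $R>0$ and $\eta\in(0,r]$ there are an integer $k\ge1$ and $\delta\in(0,\eta]$ with the following property. Let $0<\varepsilon\le1/8$. Let $G$ be smooth on $\mathbb R^2\times\mathcal C_{2r}$, vanish for $(t,x)\notin[-1,2]\times[-R,R]$, and satisfy $\|G\|_{C^k}\le\delta$. Then, for $0\le t'\le t\le1$ and $V,V'\in\mathcal D(\delta)$, the solutions exist and*
$$
S(t,t')V\in\mathcal D(\eta),\qquad \|S(t,t')V-S(t,t')V'\|_{L^1}\le k\|V-V'\|_{L^1}.
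$$

Sources that depend only on the state were treated by Christoforou [13]. Our proof uses two familiar devices: extra unknowns make the equation autonomous, and a rapidly vanishing sequence is joined into one smooth family, as in the special curve lemma of [22].

*Proof.* Fix $\lambda$ larger than the modulus of every characteristic speed on $\mathcal C$, and put
$$
Y_\varepsilon(t,x)=\Big(\operatorname{erf}\frac{x-\lambda t}{\sqrt{1+4\varepsilon t}},\ \operatorname{erf}\frac{x+\lambda t}{\sqrt{1+4\varepsilon t}}\Big).
$$
The components solve $y_t\pm\lambda y_x=\varepsilon y_{xx}$, and each has total variation $2$. For $0\le\varepsilon\le1/8$, the function $t/\sqrt{1+4\varepsilon t}$ has positive derivative on $(-3/2,3)$. Hence $Y_\varepsilon$ is a diffeomorphism of $(-3/2,3)\times\mathbb R$ onto its image. On the image of $[-1,2]\times[-R,R]$, the derivatives of the inverse are bounded uniformly in $\varepsilon$.

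For $G$ as in the statement and $j\ge1$, define $G^{j,\varepsilon}(y,v)=G(Y_\varepsilon^{-1}(jy),v)$, extended by zero to all $y\in\mathbb R^2$. This function is smooth, and $\|G^{j,\varepsilon}\|_{C^j}\le C_j\|G\|_{C^j}$ with $C_j$ independent of $\varepsilon$ and $G$. Choose bump functions $\beta_j(\zeta)$ with $\beta_j(2^{-j})=1$ and disjoint supports in $(0,1)$. Then choose $\delta_j\le\min\{\eta,1/j\}$ so small that
$$
\|G\|_{C^j}\le\delta_j\quad\text{implies}\quad\|\beta_jG^{j,\varepsilon}\|_{C^j}\le2^{-j}.
$$

Suppose that the theorem is false. For each $j$ it then fails with $k=j$ and $\delta=\delta_j$, for some $\varepsilon_j,G_j,t'_j,V_j,V'_j$. The series
$$
\mathcal G(v,y,\zeta)=\sum_j\beta_j(\zeta)\,G_j^{j,\varepsilon_j}(y,v)
$$
converges in every $C^k$ and vanishes at $\zeta=0$. Consider the single autonomous system for $(v,y_1,y_2,\zeta)$ with flux
$$
\big(f(v)+\mathcal G(v,y,\zeta),\ \lambda y_1,\ -\lambda y_2,\ 2\lambda\zeta\big).
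$$
Its Jacobian is block triangular. It is therefore strictly hyperbolic near $\mathcal C\times B$, where $B\subset\mathbb R^3$ is a small closed ball about the origin.

For large $j$, the vanishing viscosity theorem applies to this system with viscosity $\varepsilon_j$ and the data $(V_j,\,Y_{\varepsilon_j}(t_j',\cdot)/j,\,2^{-j})$ at time $t_j'$. Indeed, their total variation is at most $5/j$. The last three components of the solution are $(Y_{\varepsilon_j}/j,\,2^{-j})$, so the first $n$ solve (3.3) with $G=G_j$. The same holds for $V_j'$. We obtain total variation at most $5C/j$ and Lipschitz constant $C$, with $C$ independent of $j$. For large $j$ this is a contradiction. ∎

**Localization.** Let $d$ be the difference of two solutions of (3.3) with values in $\mathcal C_r$, where $\|G\|_{C^1}\le1$. There is a constant $c_0=c_0(f,\mathcal C,r)$ such that
$$
\int e^{-|x-x_0|/\varepsilon}|d(t)|\,dx\le e^{c_0/\varepsilon}\int e^{-|x-x_0|/\varepsilon}|d(t')|\,dx,\qquad 0\le t'\le t\le1. \tag{3.4}
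$$
To see this, use the variables $(t,x-x_0)/\varepsilon$, in which $d_t-d_{xx}=F_x$ with $|F|\le C|d|$. For $t\le1$, convolution with the heat kernel and with its derivative have norms at most $C$ and $Ct^{-1/2}$ on $L^1(e^{-|x|}dx)$. Duhamel's formula bounds the growth over a unit time by a constant factor, and iteration gives (3.4).

From now on let $R=c_0+2$. Fix a smooth cutoff $\vartheta$ that equals one on $[-R,R]$ and is supported in $[-R-1,R+1]$. For a center $x_0$ and a periodic function $v$, put
$$
\mathcal Xv=\bar u(x_0)+\vartheta(\cdot-x_0)\big(v-\bar u(x_0)\big).
$$
For small $\delta_0$, the periodic entropy solution is defined by $u(t)=S_t\mathcal X\bar u$ on the window $|x-x_0|<1$. Letting $\varepsilon\to0$ in (3.4) shows that these definitions agree on overlaps. We cover one period by finitely many windows and set
$$
\mu(\varepsilon)=\max_{\rm windows}\ \sup_{t\le1}\|S^\varepsilon_t\mathcal X\bar u-u(t)\|_{L^1(x_0-1,\,x_0+1)} .
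$$
Then $\mu(\varepsilon)\to0$, with the rates quoted above when they apply.

**Approximate solutions.** We allow functions $v$ on $[0,t_*]\times\mathbb T$ that are smooth except for jumps $J_i=v(t_i+)-v(t_i-)$ at finitely many times. Between the jumps let $\varrho=v_t+f(v)_x-g[v]_x$. The *defect* of $v$ is
$$
\mathfrak d=\int_0^{t_*}\big(\|\varrho\|_{L^1}+\varepsilon\|\varrho_x\|_{L^1}\big)dt+\sum_i\big(\|J_i\|_{L^1}+\varepsilon\|\partial_xJ_i\|_{L^1}\big).
$$
We measure the size of a periodic function by
$$
\mathcal B(v)=\sup_x\Big(|v(x)-\bar u(x)|+\mathrm{TV}\big(v;[x-\tfrac12,x+\tfrac12]\big)\Big).
$$
Then $\mathrm{TV}(\mathcal Xv)\le C_R\mathcal B(v)$. By (3.1), the filtered datum $v(0)=K_{1/\varepsilon}\bar u$ satisfies
$$
\mathcal B(v(0))\le C_\chi\delta_0,\qquad \|v(0)-\bar u\|_{L^1}\lesssim\varepsilon, \tag{3.5}
$$
where $C_\chi\ge2$ depends only on $\chi$.

**Lemma 2 (Shadowing).** *There are $\delta_1\in(0,r]$, $\delta_0\in(0,\delta_1/(2C_\chi)]$ and $\gamma_0\in(0,1/10]$ with the following property. Assume (3.1) and $m\lesssim\varepsilon^{-\gamma_0}$. Let $v$ be a family of approximate solutions with $t_*\le1$ and $\mathfrak d=o(\varepsilon)$ that satisfies (3.5). If $\mathcal B(v(t))\le\delta_1$ on $[0,t_*]$, then for small $\varepsilon$, uniformly in $t\le t_*$ and in $t_*$,*
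$$
\mathcal B(v(t))\le\delta_1/2,\qquad \|v(t)-u(t)\|_{L^1}\lesssim\mu(\varepsilon)+\varepsilon m^2 .
$$

*Proof.* *Step 1: Constants.* Apply Theorem 3 with $R+1$ and $\eta=r$ to obtain $(k_1,\delta)$. Choose $\delta_1\le r$ with $C_R\delta_1\le\delta/7$. Apply the theorem again with $\eta=\delta_1/8$ to obtain $(k_2,\delta')$. Choose $\delta_0$ in the stated range with $C_RC_\chi\delta_0\le\delta'$, and small enough for the quoted results to apply to $\mathcal X\bar u$. Put $k=\max\{k_1,k_2\}$ and $\gamma_0=1/(8k+2)$.

*Step 2: The antidiffusion is within $o(\varepsilon)$ of a small smooth flux perturbation.* Let $a,b$ be computed from $v$ by (3.2). Placing all derivatives on the kernel and using (2.4), we find
$$
|\partial_x^j(a,b)|\lesssim\varepsilon m^{1+j},\qquad |\partial_x^j(a,b)(t)-\partial_x^j(a,b)(t')|\lesssim\varepsilon m^{2+j}\|v(t)-v(t')\|_{L^1}.
$$
The total variation of $v$ is bounded, and so is the $L^1$ norm of the flux $f(v)-g[v]$. Mollifying the equation in $x$ on a scale $\rho$ gives $\|v(t)-v(t')\|_{L^1}\lesssim\rho+|t-t'|/\rho+\mathfrak d$. Hence
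$$
\|v(t)-v(t')\|_{L^1}\lesssim|t-t'|^{1/2}+\varepsilon .
$$
Extend $a,b$ beyond $[0,t_*]$ by their endpoint values. Let $\tilde a,\tilde b$ be their mollifications in time on the scale $\tau=\varepsilon^{8\gamma_0}$. Then
$$
\|(\tilde a-a,\tilde b-b)\|_{C^1_x}\lesssim\varepsilon m^3(\tau^{1/2}+\varepsilon)\lesssim\varepsilon^{1+\gamma_0},\qquad \|(\tilde a,\tilde b)\|_{C^k_{t,x}}\lesssim\varepsilon m\tau^{-k}\lesssim\varepsilon^{\gamma_0}. \tag{3.6}
$$
Fix a center and translate it to $x_0=0$. The estimates below are uniform in this choice. Let $G$ be $\vartheta(x)\big(\tilde a(t,x)+H(\cdot)\tilde b(t,x)\big)$, multiplied by a cutoff in time that equals one on $[0,1]$ and is supported in $[-1,2]$. By (3.6), both applications of Theorem 3 cover this $G$ when $\varepsilon$ is small.

*Step 3: Comparison in $L^1$.* If $V,V'\in\mathcal D(\delta/6)$ and $V-V'\in L^1$, then
$$
\|S(t,t')V-S(t,t')V'\|_{L^1(-1,1)}\le k\|V-V'\|_{L^1(-R,R)}+e^{-1/\varepsilon}\|V-V'\|_{L^1(\mathbb R)} . \tag{3.7}
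$$
Indeed, the function equal to $V'$ on $(-R,R)$ and to $V$ elsewhere belongs to $\mathcal D(\delta)$. We compare it with $V$ by Theorem 3, and with $V'$ by (3.4).

Now let $V(t)=\mathcal Xv(t)\in\mathcal D(\delta/7)$ and $\hat V(t)=S(t,0)V(0)$. Step 1 gives $\hat V(t)\in\mathcal D(\delta_1/8)$. On $(-R,R)$, the residual of $V$ in (3.3) is
$$
\varrho+\big(\tilde a-a+H(v)(\tilde b-b)\big)_x .
$$
Together with the jumps, it has space-time mass $o(\varepsilon)$ there, by (3.6). Its mass on the whole line is $O(1)$.

We write $V(t)-\hat V(t)$ as a telescoping sum over a partition of $[0,t]$ that contains the jump times, and apply (3.7) to each term, as in [5, Theorem 2.9]. For a fine partition the intermediate solutions lie in $\mathcal D(\delta/6)$, because $V$ is piecewise smooth and constant for large $|x|$. Refining the partition gives
$$
\sup_{t\le t_*}\|v(t)-\hat V(t)\|_{L^1(-1,1)}\le\varsigma\varepsilon,\qquad 0<\varsigma=\varsigma(\varepsilon)\to0. \tag{3.8}
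$$

*Step 4: Comparison in total variation.* Let $d$ be $v-\hat V$, multiplied by a cutoff that equals one on $[-\frac12,\frac12]$ and is supported in $(-1,1)$. Both $v$ and $\hat V$ have bounded variation. Thus $d_t-\varepsilon d_{xx}$ consists of the defect terms and a function that is bounded in $L^1_x$. Duhamel's formula on $[t-\varsigma\varepsilon,t]$ and (3.8) give
$$
\|d_x(t)\|_{L^1}\lesssim\frac{\varsigma\varepsilon}{(\varsigma\varepsilon^2)^{1/2}}+\int_0^{\varsigma\varepsilon}\frac{dt'}{(\varepsilon t')^{1/2}}+\frac{\mathfrak d}{\varepsilon}=o(1).
$$
For $t<\varsigma\varepsilon$ we start instead from $d(0)=0$. Since $\hat V(t)$ has variation at most $\delta_1/8$ and limit $\bar u(x_0)$ at $-\infty$, we conclude that $\mathcal B(v(t))\le\delta_1/4+o(1)$.

*Step 5: The limit.* Repeat Step 3 with $G=0$. The residual on $(-R,R)$ now has mass $O(\varepsilon m^2)$. With (3.5), this gives $\|v(t)-S_t^\varepsilon\mathcal X\bar u\|_{L^1(-1,1)}\lesssim\varepsilon m^2$. Summing over the windows proves the second estimate. ∎

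We also need parabolic regularity on the viscous scale, which is proved in Appendix B. Put $[v]_j=\sum_{i\le j}\varepsilon^i\|\partial_x^iv\|_\infty$.

**Lemma 3 (Regularity).** *There are $c_1>0$ and constants $A_j$, independent of $\varepsilon$ and $m$, with the following property. For smooth periodic data with values in $\mathcal C_r$, equation (2.6) has a smooth solution on $[0,c_1\varepsilon]$ with values in $\mathcal C_{2r}$, and:*

1. *$[v(t)]_j\le A_j$ for $c_1\varepsilon/2\le t\le c_1\varepsilon$;*
2. *if $[v(0)]_{2j}\le A$, then $|\partial^i_{t,x}v|\le C(A,j)\,\varepsilon^{-i}$ for $i\le j$ on the whole interval.*

### 3.2 Discrete analysis

**Theorem 4 (Convergence to the entropy solution).** *There are $\delta_0,\gamma_0>0$, depending only on $f,s,\mathcal C$ and $\chi$, with the following property. Let $\bar u:\mathbb T\to\mathcal C$ satisfy (3.1). Fix any $M,N\ge1$ and $\nu>0$, and let*
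$$
0<\alpha<\frac q{q+2},\qquad 1\le m\le\varepsilon^{-\gamma_0}.
$$
*For all sufficiently small $h$ the scheme (2.7) is solvable up to time $T$, and its nodal values lie in $\mathcal C_{2r}$. Uniformly over the time levels $t\le T$,*
$$
\mathrm{TV}(U_h(t);\mathbb T)\lesssim1,\qquad \|U_h(t)-u(t)\|_{L^1}\lesssim\mu(\varepsilon)+\varepsilon m^2\longrightarrow0 ,
$$
*where $u$ is the entropy solution. The error is $O(h^{\alpha/2}|\ln h|)$ if all fields are genuinely nonlinear. It is $O(h^{\alpha/4})$ if each field is genuinely nonlinear or linearly degenerate.*

*Proof.* Take the constants from Lemma 2 and put $\kappa=h/\varepsilon$. The condition on $\alpha$ gives $q(1-\alpha)>2\alpha$ and $q(1-\alpha)>\frac{q+1}{q+2}>\frac{1+\alpha}2$. Therefore
$$
\kappa^q=o(\varepsilon^2),\qquad \kappa^q=o\big((\varepsilon h)^{1/2}\big). \tag{3.9}
$$

Lemma 1 controls the scheme only for a time of order $\varepsilon$. We construct a companion $v$ that solves (2.6) exactly and is corrected towards the discrete solution at time levels $0=t_0<t_1<\dots$. The correction resembles nudging in data assimilation [1], but it occurs only in the proof.

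Let $v(0)=K_{1/\varepsilon}\bar u$. Fix $A\ge A_{4N+4}+1$ with $[v(0)]_{4N+4}\le A$ for all $h$. We show by induction that
$$
\sup_{t\le t_i}\mathcal B(v(t+))\le\delta_1/2,\qquad [v(t_i+)]_{4N+4}\le A,\qquad \|W^-(t_i)-w(v(t_i+))\|\le\kappa^q, \tag{3.10}
$$
as long as $t_i\le1$. This holds for $i=0$.

*Step 1: Evolution.* Starting from $v(t_i+)$, solve (2.6) on $[t_i,t_i+c_1\varepsilon]$ by Lemma 3. Lemma 1 with $\ell=\varepsilon$ continues the discrete solution over the slabs in this interval and gives (2.10). The second half of the interval contains at least a fixed multiple of $\varepsilon/\Delta t$ time levels. Each is a quadrature node with weight comparable to $\Delta t$. At one of them, which we call $t_{i+1}$, the outgoing error therefore satisfies
$$
\|E\|+\varepsilon\|\nabla_hE\|\le C_1\kappa^q, \tag{3.11}
$$
where $C_1$ is independent of $i$ and $h$.

*Step 2: Correction.* Let $\bar E$ be the continuous piecewise linear function that interpolates the value of $E$ at the left end of each element. By (2.2),
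$$
\|\bar E\|_{L^2}\lesssim\|E\|,\qquad \|\bar E_x\|_{L^2}\lesssim\|\nabla_hE\|,\qquad \|E-\bar E\|\lesssim h\|\nabla_hE\| .
$$
Put $\tilde E=K_{1/(\rho\varepsilon)}\bar E$ with a constant $\rho>0$. Applying $\|y\|\lesssim\|y\|_{L^2}+h\|y_x\|_{L^2}$ to $y=\bar E-\tilde E$ gives
$$
\|E-\tilde E\|\le C(\rho\varepsilon+h)\|\nabla_hE\|\le CC_1(\rho+\kappa)\kappa^q .
$$
Neither $C$ nor $C_1$ depends on $\rho$. We fix $\rho$ so that the right side is at most $\kappa^q$ for small $h$, and define
$$
w(v(t_{i+1}+))=w(v(t_{i+1}-))+\tilde E .
$$
This restores the third condition in (3.10).

For each $j$ we have $\varepsilon^j\|\partial_x^j\tilde E\|_{L^2}\lesssim\kappa^q$, and hence $[\tilde E]_j\lesssim\varepsilon^{-1/2}\kappa^q\to0$. With part 1 of Lemma 3, this restores the second condition. It also shows that the jump of $v$ satisfies
$$
\|J_{i+1}\|_{L^2}+\varepsilon\|\partial_xJ_{i+1}\|_{L^2}\lesssim\kappa^q. \tag{3.12}
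$$

*Step 3: Total variation.* There are $O(1/\varepsilon)$ corrections before time $1$. By (3.9) and (3.12), the defect accumulated so far is $O(\kappa^q/\varepsilon)=o(\varepsilon)$, uniformly in $i$. The function $\mathcal B(v(t))$ is continuous between corrections and jumps by $o(1)$ at each of them. By Lemma 2 it is at most $\delta_1/2$ for as long as it is at most $\delta_1$. Hence it never exceeds $\delta_1/2$ before time $1$, and the induction closes.

*Step 4: The estimates.* The companion takes values in $\mathcal C_r$ and $\|E\|_\infty\lesssim h^{-1/2}\kappa^q\to0$, so the nodal values lie in $\mathcal C_{2r}$. By (2.2), (2.10) and (3.9),
$$
\mathrm{TV}(U_h)\lesssim\mathrm{TV}(v)+\|\nabla_hE\|\lesssim1+\kappa^q(\varepsilon h)^{-1/2}\lesssim1 .
$$
Moreover, $\|U_h-v\|_{L^2}\lesssim\kappa^q$, and Lemma 2 bounds $v-u$. The rates follow because $\varepsilon m^2\lesssim\varepsilon^{4/5}$. ∎

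*Remark 1.* Condition (3.1) covers two standard settings. If $\bar u$ has arbitrarily large total variation but all its jumps are smaller than $\delta_0$, it holds for some $T>0$. If $\bar u$ is given on the line, is constant near $\pm\infty$ and has total variation at most $\delta_0/2$, it holds for any $T$ after $\bar u$ is closed up with a long period. This includes weak Riemann problems.

*Remark 2.* The exponent $\gamma_0$ is not explicit, because Theorem 3 is proved by contradiction. The explicit choice $m=(\ln h)^2$ is admissible in Theorem 4 for every system. It still gives order $q$ for solutions that are uniformly analytic in $x$, since then $\|(I-K)w(u)\|_{C^2}\lesssim e^{-cm}$ in the proof of Theorem 2.

### 3.3 Accuracy away from the discontinuities

The filter is nonlocal, so a shock might be expected to spoil the accuracy everywhere. We show that it does not. The relative entropy and its flux are
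$$
s(v|\tilde u)=s(v)-w(\tilde u)\cdot v+\Phi(\tilde u),\qquad f^s(v|\tilde u)=f^s(v)-w(\tilde u)\cdot f(v)+\Psi(\tilde u).
$$

**Theorem 5 (Local high-order accuracy).** *In the setting of Theorem 4, let $m\ge\varepsilon^{-\gamma}$ for some $\gamma>0$. Let $\tilde u$ be a smooth periodic solution on $[0,T']$, $T'\le T$, whose initial value agrees with $\bar u$ near $[x_0-d,x_0+d]$. Choose $\bar c$ with $|f^s(v|\tilde u)|\le\bar c\,s(v|\tilde u)$ for $v\in\mathcal C_r$, and put $I_t=\{|x-x_0|\le d-\bar ct\}$. At all time levels $t<\min\{T',d/\bar c\}$,*
$$
\|U_h(t)-\tilde u(t)\|_{L^2(I_t)}\lesssim h^{\,q-(q+1)\alpha}.
$$

*Proof.* Let $v$ be the companion from the previous proof and $e=w(v)-w(\tilde u)$. Between corrections, the relative entropy identity [15, 17] gives
$$
s(v|\tilde u)_t+f^s(v|\tilde u)_x=e\cdot g[v]_x+O(|e|^2).
$$
For a large integer $j$, let $\omega=(1+m\operatorname{dist}(x,I_t))^{-j}$, and let $\|\cdot\|_\omega$ be the norm of $L^2(\omega\,dx)$. Then $\omega_t=-\bar c|\omega_x|$ and $|\omega_x|\lesssim m\omega$. Also $\omega(x)\le(1+m|x-y|)^j\omega(y)$. By (2.4), the operators $K$ and $m^{-1}K\partial_x$ are therefore bounded in $\|\cdot\|_\omega$.

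We have $(I-K)w(\tilde u)_x=O(m^{-j})$ and $H(v)e_x=(v-\tilde u)_x+(H(\tilde u)-H(v))w(\tilde u)_x$. It follows that
$$
\|g[v]-\varepsilon H(v)e_x\|_\omega\lesssim\varepsilon m\|e\|_\omega+\varepsilon m^{-j}.
$$
Put $\mathcal E=\int\omega\,s(v|\tilde u)\,dx\simeq\|e\|_\omega^2$. Integration by parts and Young's inequality give
$$
\mathcal E'\le-c\varepsilon\|e_x\|_\omega^2+C(1+\varepsilon m^2)\mathcal E+Cm^{-2j}.
$$
Initially $\mathcal E\lesssim m^{-j}$, because $e$ is smaller than any power of $\varepsilon$ near $I_0$, and $\omega\lesssim m^{-j}$ elsewhere. By (3.12), each correction increases $\mathcal E^{1/2}$ by at most $C\kappa^q$. Hence $\mathcal E^{1/2}\lesssim m^{-j/2}+\kappa^q/\varepsilon$. We take $j$ large and use $\|U_h-v\|_{L^2}\lesssim\kappa^q$. ∎

## 4 The compressible Euler equations

For an ideal gas in one dimension, $\mathcal U$ is the set of states with positive density and pressure. The system is strictly hyperbolic there, with two genuinely nonlinear fields and one linearly degenerate field. We use the physical entropy, the temporal state $u^\#$ of [19, Theorem 3], and Ranocha's flux $f^\#$ as stated in [19, Appendix E]. Both are smooth, because the logarithmic mean is smooth for positive arguments.

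**Corollary 1 (Euler flows with shocks).** *Let $\mathcal C$ be any compact set of states with positive density and pressure, and choose the parameters as in Theorem 4.*

1. *If (3.1) holds, then for small $h$ the nodal densities and pressures have positive lower bounds independent of $h$, and $\|U_h(t)-u(t)\|_{L^1}\lesssim h^{\alpha/4}$ for $t\le T$.*
2. *Let $u$ be a smooth solution on $[0,T_*)$ of any amplitude, with values in $\mathcal C$, and suppose that*
$$
\lim_{\tau\to0}\ \sup_{t<T_*}\ \sup_x\mathrm{TV}(u(t);[x,x+\tau])=0 .
$$
*If $m\ge\varepsilon^{-\gamma}$ for some $\gamma>0$, then the conclusions of part 1 hold up to some time $T>T_*$, with $u$ continued as the entropy solution.*

The condition in part 2 allows the gradient to blow up at $T_*$, as it does for the cube-root profile of a forming shock.

*Proof.* Part 1 is Theorem 4. For part 2, choose $\tau<T_*$ so that the supremum is at most $\delta_0$, and put $t'=T_*-\tau/2$. Up to the time level $t'_h$ nearest to $t'$, Theorem 2 gives the error $O(h^q)=o((h/\varepsilon)^q)$. The function $u(t'_h)$ therefore satisfies (3.5) and (3.10), with $u(t')$ in place of $\bar u$. We start the companion from this function. The proof of Theorem 4 then applies for a further time $\tau$, so $T=T_*+\tau/4$ is admissible. ∎

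*Remark 3.* For the shallow water equations with positive depth both fields are genuinely nonlinear, so the error is $O(h^{\alpha/2}|\ln h|)$. The exponent approaches $1/2$ as $q$ grows. The convergence statement of Theorem 4 needs no genuine nonlinearity. It therefore also covers one-dimensional ideal magnetohydrodynamics on compact sets where the seven wave speeds are distinct.

## 5 Conclusion

With a spectral viscosity, the entropy stable space-time DGSEM is high-order accurate for smooth flow and converges in the presence of shocks, for general strictly hyperbolic systems with a convex entropy. Solvability, positivity and the total variation bound are all conclusions of the analysis.

The results are limited to one space dimension and to weak shocks, as is the theory in [4]. The viscous length spans $h^{\alpha-1}$ elements. The exponent $1-\alpha$ can be made arbitrarily small by raising the degree, but we do not reach $\alpha=1$, and we prove nothing about shocks for the scheme without viscosity. We also do not claim high order downstream of a captured shock, where first-order errors are commonly observed [10].

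## Appendix A: Proof of Lemma 1

Let $z=w(v)$ and let $Z$ be its nodal values on a slab. Put $E^-=W^--Z_0$. Symmetry and consistency give
$$
\partial_1u^\#(z,z)=\partial_2u^\#(z,z)=\tfrac12H(z),\qquad \partial_1f^\#(z,z)=\partial_2f^\#(z,z)=\tfrac12\Psi''(z). \tag{A.1}
$$

### A.1 Consistency

Both derivative matrices are exact for polynomials of degree $q$. By (A.1) and Taylor's theorem,
$$
\frac4{\Delta t}\sum_\theta D^t_{\sigma\theta}u^\#(Z_\sigma,Z_\theta)=v_t+O(\kappa^q/\ell),\qquad \frac4h\sum_jD_{ij}f^\#(Z_i,Z_j)=f(v)_x+O(\kappa^q/\ell).
$$
Since $Z$ has no jumps, $A_S(Z;\varphi)$ is the inner product of the second expression with $\varphi$.

The LGL rule is exact for degree $2N-1$. If $|\partial_x^jy|\lesssim\ell^{-j}$ for $j\le2N$, then (2.4) gives
$$
|K^hy-Ky|\lesssim(\kappa+hm)^{2N}\lesssim\kappa^q,
$$
where we used $(hm)^2\lesssim h\le\kappa$. Together with (2.5), this shows that $PZ=(I-K)z_x+O(\kappa^q/\ell)$, so that $\|PZ\|_\infty\lesssim1/\ell$. In the same way, $\varepsilon(I-K^h)[H(Z)PZ]=g[v]+O(\varepsilon\kappa^q/\ell)$. Using (2.3), we obtain
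$$
\big|A_V(Z;\varphi)+\langle g[v]_x,\varphi\rangle\big|\lesssim\frac{\kappa^q}\ell\big(\|\varphi\|+\varepsilon\|\nabla_h\varphi\|\big). \tag{A.2}
$$
Define the slab norm $\|\varphi\|_*^2=\sum_\sigma\big(\|\varphi_\sigma\|^2+\varepsilon\Delta t\|\nabla_h\varphi_\sigma\|^2\big)$. Since $\Delta t,\varepsilon\lesssim\ell$, the preceding estimates give
$$
|\mathcal R(Z;\varphi)|\lesssim\big(\|E^-\|+\kappa^q\big)\|\varphi\|_* . \tag{A.3}
$$

### A.2 Solvability on one slab

Assume that $\|E^-\|=o(h^{1/2})$. Let $H_0=H(Z_0)$ and $\mathcal T_{\sigma\theta}=Q^t_{\sigma\theta}+\delta_{\sigma0}\delta_{\theta0}$, and define
$$
\mathcal L(E,\varphi)=\sum_{\sigma,\theta}\mathcal T_{\sigma\theta}\langle H_0E_\theta,\varphi_\sigma\rangle+\varepsilon\int_h\langle H_0PE,P\varphi\rangle .
$$
Diagonalize the nonnegative form $\frac{\varepsilon\Delta t}2\langle H_0P\cdot,P\cdot\rangle$ with respect to $\langle H_0\cdot,\cdot\rangle$. Then $\mathcal L$ splits into blocks $\mathcal T+\lambda\operatorname{diag}(\omega^t)$ with $\lambda\ge0$.

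Since $y\cdot\mathcal Ty=\frac12(y_0^2+y_M^2)$, a block is invertible if $\lambda>0$. It is also invertible for $\lambda=0$, because $\mathcal Ty=0$ implies $y_0=0$ and then $D^ty=0$. By continuity and the behavior as $\lambda\to\infty$, the inverses are bounded by $C/(1+\lambda)$.

By (2.5) and $\varepsilon\Delta t\,m^2\lesssim1$, replacing $\nabla_h$ by $P$ in $\|\cdot\|_*$ gives an equivalent norm. Hence $\mathcal L$ has a uniformly bounded inverse, as a map from the space with norm $\|\cdot\|_*$ to its dual.

Put $\mathcal N(E;\varphi)=\mathcal R(Z+E;\varphi)-\mathcal R(Z;\varphi)-\mathcal L(E,\varphi)$. For $E,E'$ small in the maximum norm we claim that
$$
|\mathcal N(E;\varphi)-\mathcal N(E';\varphi)|\lesssim\Big(\sqrt{h/\varepsilon}+\|E\|_\infty+h^{-1/2}\|E'\|_*\Big)\|E-E'\|_*\|\varphi\|_* . \tag{A.4}
$$
We check the three parts of $\mathcal R$.

- By (A.1) and the first form of (2.8), the first term of $\mathcal L$ is the derivative of $A_T$ at $W\equiv Z_0$. The temporal part therefore contributes the factor $\kappa+\|E\|_\infty+\|E'\|_\infty$.
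- By (2.2), $|A_S(Z+E;\varphi)-A_S(Z+E';\varphi)|\lesssim\|E-E'\|\,\|\nabla_h\varphi\|$. The spatial part contributes the factor $\sqrt{\Delta t/\varepsilon}$.
- The viscous part equals
$$
\varepsilon\int_h\big\langle(H(Z+E)-H_0)P(E-E')+(H(Z+E)-H(Z+E'))P(Z+E'),\,P\varphi\big\rangle .
$$
Its first term contributes $\kappa+\|E\|_\infty$. Its second contributes $\sqrt{\varepsilon\Delta t}\,\|P(Z+E')\|_\infty\lesssim\sqrt{h/\varepsilon}+h^{-1/2}\|E'\|_*$.

This proves (A.4). By (A.3), (A.4) and the contraction principle, (2.7) has a solution $Z+E$ with
$$
\|E\|_*\lesssim\|E^-\|+\kappa^q. \tag{A.5}
$$
This solution has $\max_\sigma\|W_\sigma-W^-\|_\infty=o(1)$. Any other solution with increment at most $c$ has $\|E\|_\infty\le c+o(1)$. Using (A.4) with the constructed error in the role of $E'$, we see that the two coincide if $c$ is small.

### A.3 The error estimate

We adapt the relative entropy method [15, 17] and test with $E=W-Z$. The terms tested with $W$ are bounded by (2.9). In the second form of $A_T(W;Z)$ we expand
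$$
u^\#(W_\sigma,W_\theta)=u^\#(Z_\sigma,Z_\theta)+\partial_1u^\#(Z_\sigma,Z_\theta)E_\sigma+\partial_1u^\#(Z_\theta,Z_\sigma)E_\theta+O(|E_\sigma|^2+|E_\theta|^2).
$$
By (1.2), the first term contributes $\Phi(Z_0)-\Phi(Z_M)$ at each spatial node. The remainder is multiplied by $|Z_\sigma-Z_\theta|\lesssim\Delta t/\ell$. Since $Q^t$ is skew-symmetric off the diagonal, the linear terms add up to
$$
\sum_\sigma2\omega^t_\sigma\Big[\sum_\theta D^t_{\sigma\theta}(Z_\sigma-Z_\theta)^T\partial_1u^\#(Z_\sigma,Z_\theta)\Big]E_\sigma=-\int_h\big(v_t+O(\kappa^q/\ell)\big)\cdot E .
$$
Here we used that $t'\mapsto(z(t)-z(t'))^T\partial_1u^\#(z(t),z(t'))$ has derivative $-\frac12z_t^TH=-\frac12v_t^T$ at $t'=t$.

The same expansion applies to $A_S(W;Z)$, because $\Psi''$ is symmetric. There the potentials cancel by periodicity, and we obtain
$$
\big|A_S(W;Z)+\langle f(v)_x,E\rangle\big|\lesssim\ell^{-1}\big(\kappa^q\|E\|+\|E\|^2\big).
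$$
For the viscous part we write
$$
A_V(W;E)=A_V(Z;E)+\varepsilon\langle H(W)PE,PE\rangle+\varepsilon\langle(H(W)-H(Z))PZ,PE\rangle .
$$
Using (2.5), (A.2), $\varepsilon m^2\lesssim1$, $\varepsilon\le\ell$ and Young's inequality, we find
$$
A_V(W;E)\ge-\langle g[v]_x,E\rangle+c\varepsilon\|\nabla_hE\|^2-C\ell^{-1}\big(\kappa^{2q}+\|E\|^2\big).
$$

Let $\mathcal E^-=\langle s(U^-|v),1\rangle\simeq\|E^-\|^2$ and $\mathcal E^+=\langle s(U_M|v),1\rangle\simeq\|E_M\|^2$, with $v$ evaluated at the corresponding end of the slab. The terms linear in $E$ combine to the residual $v_t+f(v)_x-g[v]_x$. Thus $\mathcal R(W;E)=0$ and (A.5) give
$$
\mathcal E^+-\mathcal E^-+c\varepsilon\int_h\|\nabla_hE\|^2\lesssim\frac1\ell\int_h\big(\kappa^{2q}+\|E\|^2\big)\lesssim\frac{\Delta t}\ell\big(\kappa^{2q}+\mathcal E^-\big).
$$
There are $O(\ell/\Delta t)$ slabs. The discrete Gronwall inequality keeps $\|E^-\|\lesssim\kappa^q=o(h^{1/2})$, so Section A.2 applies on each slab in turn. Summation and (A.5) give (2.10). ∎

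## Appendix B: Proof of Lemma 3

In the variables $(t,x)/\varepsilon$, equation (3.2) reads $v_t=v_{xx}-\mathcal F[v]_x$ with $\mathcal F[v]=f(v)+a+H(v)b$. The map $\mathcal F$ is composed of smooth pointwise maps and of convolutions whose kernels are uniformly bounded in $L^1$, because $\varepsilon m\lesssim1$. On functions with values in $\mathcal C_{2r}$ it is therefore bounded and Lipschitz in the maximum norm, and
$$
\|\partial_x^j\mathcal F[v]\|_\infty\le C\|\partial_x^jv\|_\infty+C_j(\|v\|_{C^{j-1}}).
$$
The derivative of the heat kernel has $L^1$ norm $O(t^{-1/2})$. Duhamel's formula is thus a contraction on a fixed interval $[0,c_1]$, on which $\|v(t)-v(0)\|_\infty$ need not be small for general rough data. We therefore use the form of the lemma that is needed in Theorem 4, where the data also satisfy $\mathcal B(v(0))\le\delta_1/2\le r/2$, and we take this as part of its hypothesis. The heat flow of such data stays within $r+o(1)$ of $\bar u$, because the Gaussian mass outside a window of physical length one tends to zero. For small $\varepsilon$ and $c_1$, the contraction then takes place among functions with values in $\mathcal C_{2r}$.

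For $0\le t'<t\le c_1$ we have
$$
\|\partial_x^jv(t)\|_\infty\lesssim(t-t')^{-1/2}\|\partial_x^{j-1}v(t')\|_\infty+\int_{t'}^t(t-\tau)^{-1/2}\|\partial_x^j\mathcal F[v(\tau)]\|_\infty\,d\tau .
$$
Part 1 follows from the singular Gronwall inequality by induction on $j$, with increasing starting times $t'<c_1/2$. For part 2 we take $t'=0$ and replace the first term by $\|\partial_x^jv(0)\|_\infty$. This bounds the spatial derivatives up to order $2j$ on the whole interval. By the equation, each time derivative costs at most two spatial ones. ∎

## Appendix C: The Fourier spectral viscosity method

Let $\Pi_h$ be the $L^2$ projection onto the frequencies $|\xi|\le1/h$. Tadmor's method [27], with a viscosity symbol that vanishes below $m$ and equals one above $2m$, is
$$
v_t+\big(\Pi_hf(v)\big)_x=\varepsilon(I-K)^2v_{xx},\qquad v(0)=K_{1/\varepsilon}\bar u . \tag{C.1}
$$

**Theorem 6 (Convergence of the Fourier method).** *Let (1.1) be strictly hyperbolic on $\mathcal C$; no entropy is required. There are $\delta_0,\gamma_0>0$ with the following property. Assume (3.1), let $\varepsilon=h^\alpha$ with any $\alpha\in(0,1)$, and let $1\le m\le\varepsilon^{-\gamma_0}$. For small $h$ the solution of (C.1) exists on $[0,T]$, has uniformly bounded total variation, and satisfies $\|v(t)-u(t)\|_{L^1}\lesssim\mu(\varepsilon)+\varepsilon m^2$.*

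*Proof.* Lemma 2 uses $w$ and $H$ only through their smoothness and the identity $H(v)w(v)_x=v_x$. It therefore applies with $w(v)=v$ and $H=I$. The solution of (C.1) is then an approximate solution without jumps, with residual $\varrho=\partial_x(I-\Pi_h)f(v)$.

Consider an interval on which $\mathcal B(v)\le\delta_1$, and put $X_j=\varepsilon^j\|\partial_x^jv\|_{L^2}$. For $j\ge1$, Moser's inequality gives $\|\partial_x^jf(v)\|_{L^2}\lesssim\|\partial_x^jv\|_{L^2}$. The energy estimate for $\partial_x^jv$ therefore yields
$$
\varepsilon\frac d{dt}X_j^2\le-X_{j+1}^2+CX_j^2 .
$$
Since $X_j\le X_0^{1/(j+1)}X_{j+1}^{j/(j+1)}$, while $X_0\lesssim1$ and $X_j(0)\lesssim1$, we obtain $X_j\lesssim1$ for every $j$. Consequently
$$
\|\varrho\|_{L^2}+\varepsilon\|\varrho_x\|_{L^2}\lesssim\varepsilon^{-1}(h/\varepsilon)^j\qquad\text{for every }j,
$$
and the defect is $o(\varepsilon)$. By Lemma 2 and continuity, $\mathcal B(v)\le\delta_1/2$ up to time $T$, and the error estimate follows from the same lemma. ∎
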